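\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\Acc}{\mathsf{Acc}}
\newcommand{\Bad}{\mathsf{Bad}}
\newcommand{\BQP}{\mathcal{BQP}}
\newcommand{\NP}{\mathcal{NP}}
\newcommand{\QMA}{\mathcal{QMA}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Black-Box Concurrent Zero-Knowledge against Quantum Verifiers\\
Is Impossible, Even with Bare Public-Keys}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Concurrent zero-knowledge for $\NP$ has black-box simulators against classical
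verifiers. Against quantum verifiers it has been known only for an a priori
bounded number of sessions. We show that this restriction is inherent: only
problems in $\BQP$ have black-box concurrent zero-knowledge arguments against
quantum verifiers, whatever the polynomial number of rounds. The result is
unconditional. It holds for private coins, quantum messages, parallel
scheduling and simulation error $1-1/\mathrm{poly}(n)$, in the plain model and
in the bare public-key model. The proof uses a property, resembling the secret-key independence of
Yao, Yung and Zhao, that a quantum verifier can force on every
black-box simulator.
\end{abstract}

\tableofcontents

\section{Introduction}

A zero-knowledge (ZK) protocol deployed on a network must stay secure when one
adversary plays the verifier in many sessions at once \cite{DNS98}. For
classical adversaries this is achievable. Under standard assumptions, every
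language in $\NP$ has a concurrent ZK proof with $\tilde O(\log n)$ rounds and
a black-box simulator \cite{RK99,KP01,PRS02}. In the bare public-key (BPK)
model, where players post uncertified keys before any interaction, a constant
number of rounds suffices \cite{CGGM00}, even for concurrent non-malleability
\cite{YYZ09}.

Unfortunately, these simulators record what the verifier says and then rewind
it, which can destroy the state of a quantum verifier. Watrous \cite{Wat09}
overcame this for a single session. Ananth, Chung and La Placa \cite{ACL21}
asked whether ZK against quantum verifiers can be made secure under concurrent
composition. They gave a black-box solution for \emph{bounded} concurrency,
where the number $m$ of sessions is fixed before the protocol is designed and
the number of rounds grows as $m^7$. The case of an arbitrary polynomial number
of sessions was left open.

In this work we settle the question for black-box simulation. The answer is
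negative.

\subsection{Our contributions}

Our main result (Theorem~\ref{main}) is the following.
\begin{quote}\em
Suppose that a $k$-round argument for a problem $\cL$ is black-box ZK against
quantum verifiers that run $\omega(k^5\log^2 n)$ sessions in parallel. Then
$\cL\in\BQP$.
\end{quote}
Here $k$ is any polynomial. The protocol may use private coins, quantum
messages and bare public-keys. It needs only stand-alone computational
soundness. The simulator may run in expected polynomial time and may have error
as large as $1-1/\mathrm{poly}(n)$. There are three consequences.
\begin{itemize}
\item There is no black-box concurrent ZK argument for $\NP$ against quantum
verifiers unless $\NP\subseteq\BQP$, and likewise for $\QMA$.
\item For bounded concurrency, the number of rounds must grow polynomially with
the number of sessions, as it does in \cite{ACL21}.
\item Outside $\BQP$, constant-round black-box $\epsilon$-ZK protocols, such as
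those of \cite{CCY21}, lose black-box simulatability when $\log^3 n$ copies run
in parallel and may be aborted individually.
\end{itemize}

Our proof uses a property resembling the \emph{secret-key independence} of Yao, Yung and Zhao
\cite{YYZ09}. In their setting two secret-keys explain the same public-key.
They require that the simulated transcript, \emph{together with the simulator's
own state information}, be independent of which key was used. A reduction can
then exchange one key for the other. Our property concerns two hidden
explanations of the same abort. A verifier that holds the two explanations in
superposition can test the independence, so every black-box simulator has to
satisfy it. We then show that exchanging the explanations, one round at a time,
turns the simulator into a cheating prover.

\subsection{Related works}

Classically, black-box concurrent ZK needs $\tilde\Omega(\log n)$ rounds
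\cite{CKPR01}. Pass, Tseng and Wikstr\"om \cite{PTW09} ruled out
\emph{public-coin} black-box parallel ZK for any number of rounds, in the plain
and BPK models. As in their proof, we use many sessions to dilute the
simulator's influence on a typical one. Their theorem cannot extend to private
coins classically, because of \cite{RK99}.

For quantum simulators, Jain, Kolla, Midrijanis and Reichardt \cite{JKMR06}
ruled out three-message proofs and constant-round public-coin proofs. The
closest earlier work is that of Chia, Chung, Liu and Yamakawa \cite{CCLY21},
who ruled out all \emph{constant-round} black-box ZK arguments with negligible
simulation error. Chia, Chung, Liang and Liu \cite{CCLL24} extended this to
quantum messages, and named concurrent lower bounds as a direction for future
work. To our knowledge, no impossibility result covered private-coin protocols
with polynomially many rounds. On the positive side, besides \cite{ACL21} there
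are bounded-concurrent simulation-sound arguments \cite{GLM23}, and a
non-black-box protocol for bounded parallel composition in which one abort ends
all sessions \cite{ABGKM21}.

Several ingredients of our proof have earlier sources. Two-key arguments go
back to \cite{NY90}. Randomly aborting verifiers appear in \cite{CKPR01,BL02}.
A verifier that superposes two abort behaviours, and whose control qubit is
then checked for coherence, appears in \cite{CCLY21}. Haitner \cite{Hai09} used
random termination to let a reduction continue a session without the verifier's
private coins. The reflection by which our verifier moves between rounds is
modelled on Zhandry's compressed oracle \cite{Zha19}. Lemma~\ref{chain} plays
the role of the chain rule in Raz's parallel repetition theorem \cite{Raz98}.
Singular value transformation \cite{GSLW19} was used for parallel repetition of
quantum arguments in \cite{BQSY24}; see also \cite{HK25,BHKS26}. Those
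reductions start from a prover, which interacts in a straight line, whereas
ours starts from an algorithm that rewinds. The only outside result used in our
proofs is the theorem of \cite{GSLW19} recalled in Section~\ref{svt}.

\section{Preliminaries}

\textbf{Basic notation.} We write $n=|x|$ and $[t]=\{1,\dots,t\}$. QPT means
uniform quantum polynomial time. Numbers of rounds and of sessions are
polynomially bounded, efficiently computable functions of $n$. Hilbert spaces
are finite-dimensional, vectors need not be normalized, and identity factors
are omitted. A \emph{contraction} is an operator of norm at most $1$. For
Hermitian operators, $A\preceq B$ means that $B-A$ is positive semidefinite.

\begin{definition}[argument system]\label{arg}
A $k$-round verifier $V$ has a private register $Y$, a message register $M$ and
a key register $K$. On input $x$ it is given by a state $\ket\kappa$ of $(Y,K)$,
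unitaries $V_1,\dots,V_k$ on $(Y,M)$ and a projector $\Acc$ on $Y$, all
implementable in QPT. The prover first receives $K$. In round $i$ it sends $M$,
and $V$ applies $V_i$ and returns $M$. Finally $V$ measures $\Acc$. The pair
$\langle P,V\rangle$ is an \emph{argument} for a promise problem
$\cL=(\cL_{yes},\cL_{no})$ if the following hold.
\begin{itemize}
\item Completeness. For $x\in\cL_{yes}$, the prover $P$ with a witness for $x$
is accepted except with negligible probability.
\item Soundness. For $x\in\cL_{no}$, every family of polynomial-size quantum
circuits is accepted with negligible probability.
\end{itemize}
\end{definition}

A classical verifier is a special case. It keeps its coins in uniform
superposition in $Y$ and uses them only as controls. The unitary $V_i$ swaps the
incoming message into a blank part of $Y$ and writes the reply into $M$, and
$\Acc$ is diagonal. Since $Y$ then determines the transcript, measuring the
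messages in transit does not change any acceptance probability.

\subsection{Singular value transformation}\label{svt}

A circuit \emph{implements} a contraction $X$ if it uses ancillas prepared in
$\ket0$ and, on the outcome that they are all measured as $0$ at the end, acts
as $X$. We call this outcome \emph{success}. Implementations can be composed
and adjoined. Efficient unitaries and efficiently measurable projectors have
efficient implementations.

For $0<\delta\le1$ define the contraction
\[ f_\delta(X)=(XX^\dagger+\delta^2I)^{-1/2}X . \]
It replaces each singular value $\sigma$ of $X$ by
$g(\sigma)=\sigma/\sqrt{\sigma^2+\delta^2}$. If $X$ is block-diagonal, then
$f_\delta$ acts block by block. If $U$ is unitary, then
$f_\delta(XU)=f_\delta(X)U$.

We use the following theorem of Gily\'en, Su, Low and Wiebe \cite{GSLW19}.
\emph{Let $p$ be a real odd polynomial of degree $d$ with $|p|\le1$ on
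$[-1,1]$. If a circuit of size $s$ implements $X=\sum_r\sigma_r\ket{l_r}\bra{r}$
(a singular value decomposition), then a circuit of size $O(ds)$ on the same
registers and further ancillas implements $\sum_r p(\sigma_r)\ket{l_r}\bra r$.}

\begin{proposition}\label{impl}
If a circuit of size $s$ implements $X$, then for every $\beta>0$ a circuit of
size $\mathrm{poly}(s,1/\delta,1/\beta)$ implements a contraction within
$\beta$ of $f_\delta(X)$ in operator norm.
\end{proposition}

\textbf{Proof} (of Proposition \ref{impl}). The function $g$ is odd, bounded by
$1$ and $(1/\delta)$-Lipschitz. Its $d$-th Bernstein polynomial on $[-1,1]$ is
therefore odd, bounded by $1$, and within $1/(\delta\sqrt d)$ of $g$. Take
$d=\lceil(\delta\beta)^{-2}\rceil$ and apply the theorem. \hfill$\square$

\medskip
Rotation angles are hard-wired. Rounding them to a finite gate set costs an
exponentially small error, which the slack in our bounds absorbs.

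\section{The Quantum Concurrent Setting in the BPK Model}

We first explain which ability of a concurrent verifier we exploit, and then
define the setting.

\subsection{Motivation for session-wise aborts}

In concurrent ZK the sessions are independent instances of the prover. If the
verifier aborts one of them, the others go on, and the simulator must complete
them. This is the setting of \cite{ACL21}, and every classical concurrent
simulator copes with it.

For a quantum simulator the pattern of aborts is a measurement outcome. If all
sessions abort together, the outcome is essentially one bit, and the simulator
can guess it. If $m$ sessions abort separately, the outcome has entropy
proportional to $m$. This is the only feature of concurrency that we need. Our
verifier runs its sessions in lock-step, which is one of the schedules that
concurrent ZK must handle.

\subsection{The setting, and black-box simulation}

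\textbf{The BPK model.} In the plain model the register $K$ is empty. In the
BPK model \cite{CGGM00} the verifier generates a public-key $PK(\rho)$ from
coins $\rho$, and
\[ \ket\kappa=2^{-|\rho|/2}\sum_\rho\ket{\rho,0}_Y\ket{PK(\rho)}_K . \]
The coins $\rho$ are afterwards used only as controls, so this is equivalent to
sampling the key classically. A malicious verifier may register any polynomial
number of keys. The public file is given to the simulator.

\textbf{The adversary.} An $m$-session parallel verifier $V^*$ has private
registers, which start in an auxiliary quantum state. For each session $j$ it
also has a message register $M_j$ and a flag qubit $B_j$. It is given by QPT
unitaries $W_1,\dots,W_k$ on all these registers. In round $i$ each prover
instance that is still running places its message in $M_j$, the flags are set
to $0$, and $W_i$ is applied. The flags are then measured, and $B_j=0$ means
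that session $j$ is aborted. For a classical protocol the $M_j$ are measured as
well. The output of $V^*$ is the final state of its private registers.

\textbf{The simulator.} We use the standard notion of quantum black-box access
\cite{Unr12,CCLY21,ACL21}. The simulator $S$ gets $x$ and the public file. It
acts freely on the registers $M_j,B_j$ and on its own workspace. It acts on the
private registers of $V^*$ only through the oracle
\[ O=\sum_{i=0}^k\proj i_Q\otimes W_i\qquad(W_0=I) \]
and its inverse, where $Q$ belongs to $S$. The simulated output is the state of
the private registers when $S$ halts. As in \cite{CCLY21}, an expected
polynomial-time simulator measures after each step whether it has halted.

\begin{definition}[black-box parallel ZK]\label{zk}
An argument is \emph{$(m,\epsilon)$-black-box parallel ZK} if for every
$m$-session parallel verifier $V^*$ there is a uniform expected polynomial-time
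simulator $S$ with the following property. For all $x\in\cL_{yes}$, witnesses,
auxiliary states and public files, every QPT distinguisher has advantage at
most $\epsilon(n)$ plus a negligible amount between the real and the simulated
output.
\end{definition}

Black-box concurrent ZK implies this property with $\epsilon=0$ for every
polynomial $m$. Black-box concurrent $\epsilon$-ZK implies it with
$\epsilon=1/2$.

\textbf{Notes:} Some authors describe $V^*$ by one unitary with a round
counter. A simulator can emulate that oracle from $O$ by keeping the counter
itself, and our distinguisher does not read it. Provers may also register keys,
as in \cite{YYZ09}. Such a key is just one more classical parameter: the
decision procedure below samples it honestly, and the cheating prover
hard-wires a good value.

\section{Cutoff Independence}\label{attack}

In \cite{YYZ09}, secret-key independence is a property that is proved for one particular
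simulator. We now build a verifier that can check such a property.

\subsection{The cutoff attack}

Let $N=k+1$. Our verifier has two reasons to abort a session. One is a
\emph{cutoff} $\ell\in[N]$, chosen in advance, which forbids answering round
$\ell$ and all later rounds. The other is a \emph{stop coin}, tossed in each
round. Both are kept in superposition. The stop coin of round $i$ has the
\emph{fresh} state
\[ \ket{\chi_i}=\sqrt{1-p_i}\,\ket0+\sqrt{p_i}\,\ket1,\qquad p_i=\frac1{N+1-i}. \]
With these biases the position of the first $1$ is uniform on $[N]$, where
position $N$ means that there is none. The verifier $V^*$ is described in
Figure~\ref{ver}.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.93\textwidth}\small
\begin{description}
\item[Private registers.] A level $D\in\{0,\dots,k\}$, initially $0$. For each
session $j\in[m]$:
\begin{itemize}
\item a register $Y_j$, with $(Y_j,K_j)$ initially $\ket\kappa$; the $K_j$ form
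the public file;
\item a cutoff $H_j$, initially $N^{-1/2}\sum_{\ell\in[N]}\ket\ell$;
\item stop coins $C_{1,j},\dots,C_{k,j}$, initially
$\ket{\chi_1},\dots,\ket{\chi_k}$.
\end{itemize}
\item[Answering round $i$.] Let $\widetilde V_i$ apply $V_i$ to $(Y_j,M_j)$ and
flip $B_j$. Let $G_{i,j}$ apply $\widetilde V_i$ controlled on
\[ H_j>i\quad\text{and}\quad C_{1,j}=\dots=C_{i,j}=0 . \]
Put $G_i=\bigotimes_jG_{i,j}$.
\item[Changing level.] Let $\Pi_{i,j}=\proj{\chi_i}$ on $C_{i,j}$, and
$\Pi_i=\bigotimes_j\Pi_{i,j}$. Put
\[ J_i=\ket i\bra{i-1}_D\otimes\Pi_i,\qquad F_i=G_iJ_i . \]
\item[The unitary of round $i$.]
$W_i=I+F_i+F_i^\dagger-F_i^\dagger F_i-F_iF_i^\dagger$.
\end{description}
\end{minipage}}
\caption{\label{ver}\small The cutoff verifier $V^*$}
\end{figure}

The operator $W_i$ can be applied in three steps. Undo $G_i$ if $D=i$. Exchange
the values $i-1$ and $i$ of $D$ if all stop coins of round $i$ are fresh. Apply
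$G_i$ if $D=i$. Hence $W_i$ is an efficient unitary and is its own inverse. In
particular $O^\dagger=O$.

\subsection{Formulating cutoff independence}

Suppose that the first stop coin equal to $1$ is that of round $i$. Then the
cutoffs $i$ and $i+1$ produce the same interaction, so nothing outside $V^*$
should depend on which of them holds. Let
$\ket{d_i}=(\ket i-\ket{i+1})/\sqrt2$, and define
\begin{align*}
\Bad_j={}&\sum_{i=1}^k\proj{d_i}_{H_j}\otimes
 \proj{0^{i-1}1}_{C_{1,j}\cdots C_{i,j}}\\
&+\proj N_{H_j}\otimes\proj{0^k}_{C_{1,j}\cdots C_{k,j}}\otimes(I-\Acc)_{Y_j}.
\end{align*}
The summands are projectors with mutually exclusive coin patterns, so $\Bad_j$
is a projector. The sum over $i$ detects dependence on the cutoff. The last
term detects a completed session that is rejected. Let $P_{\ge i}$ be the
projector onto $D\ge i$.

\begin{definition}[cutoff-independence test]
For $Z\subseteq[m]$ let $T_Z=P_{\ge k}\prod_{j\in Z}(I-\Bad_j)$. The output of
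$V^*$ \emph{passes} if the projective measurement $T_{[m]}$ accepts it.
\end{definition}

The factors of $T_Z$ act on different registers, and $T_Z$ is efficiently
measurable.

\begin{lemma}\label{real}
For $x\in\cL_{yes}$, the real output of $V^*$ passes except with negligible
probability.
\end{lemma}

\textbf{Proof} (of Lemma \ref{real}). Before round $i$ of a real execution we
have $D=i-1$, and the stop coins of round $i$ are untouched. On such states
$W_i$ acts as $\ket i\bra{i-1}_D\otimes G_i$. So $D=k$ at the end, the sessions
are independent, and cutoffs and stop coins serve only as controls.

Purify the prover and the measurements on the channel. Let $\varphi_t$ be the
final state of a session in which exactly the rounds $1,\dots,t-1$ are
answered. For $c\in\{0,1\}^k$ let $s(c)\in[N]$ be the position of the first $1$,
and let $\alpha_c$ be the amplitude of $c$ in
$\ket{\chi_1}\cdots\ket{\chi_k}$. The final state of session $j$ is
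\[ N^{-1/2}\sum_{\ell,c}\alpha_c\,\ket\ell\ket c\otimes\varphi_{\min(\ell,s(c))}. \]
If $s(c)=i\le k$, the terms $\ell=i$ and $\ell=i+1$ carry the same vector
$\varphi_i$. Hence the first $k$ summands of $\Bad_j$ annihilate the state. The
last summand has probability at most the completeness error, because
$\varphi_N$ is a complete honest execution. A union bound over $j$ finishes the
proof. \hfill$\square$

\subsection{Discussions and clarifications}

\textbf{Why classical simulators fail the test.} A classical simulator looks
ahead in a session, records an answer to round $i$, and rewinds. The record
shows that the cutoff exceeds $i$. If the stop coin later ends that session in
round $i$, the superposition of the cutoffs $i$ and $i+1$ is already broken.

\textbf{Why one session is not enough.} With a single session, a simulator can
bias the stop coins by post-selection, or erase its record once it sees the
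abort. So the attack does not conflict with \cite{Wat09}. With many sessions,
polynomially many queries can bias only a few of the stop coins noticeably. The
next section makes this precise.

\section{Impossibility of Black-Box Concurrent ZK}

\textbf{High-level overview of the proof.} We decide $x$ by running the
simulator with $V^*$ and applying the test. The work lies in turning a
simulator that passes into a cheating prover.

The prover embeds the real verifier in one session. It can produce the
simulator's \emph{final} state for cutoff $1$ on its own, because that session
is then never answered. Suppose that it holds the final state for cutoff $i$.
By cutoff independence it may regard this as the state for cutoff $i+1$ in
which the stop coin of round $i$ came up $1$. It then takes the simulator back
to the last moment at which round $i$ was entered. There the stop coin is
nearly fresh, so the state is nearly the same for both values of the coin. The
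prover lets the real verifier answer round $i$ and takes the simulator forward
again. No later round of the session is answered in either direction, so the
verifier's private register is not needed. The prover now holds the final state
for cutoff $i+1$. The errors add up over the rounds, which is why $k$ can be
any polynomial.

\begin{theorem}\label{main}
Let $\langle P,V\rangle$ be a $k$-round argument for $\cL$, in the plain model
or the BPK model, with classical or quantum messages. Suppose that it is
$(m,\epsilon)$-black-box parallel ZK, where $m/(k^5\log^2n)\to\infty$ and
$\epsilon\le1-1/p(n)$ for a polynomial $p$. Then $\cL\in\BQP$.
\end{theorem}

The theorem rests on the following reduction, which holds for every input $x$.

\begin{proposition}\label{red}
Let $0<\gamma\le1$. Let $S$ be a circuit of size $s$ that makes $q$ queries to
the cutoff verifier on input $x$, where $q$ is a power of two. Suppose that the
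simulated output passes with probability at least $\gamma$, and that
\begin{equation}\label{mbound}
m\ \ge\ 1600\,N^5\Big(2+\ln\frac{40N^2q}{\sqrt\gamma}\Big)^2 .
\end{equation}
Then some prover of size $\mathrm{poly}(n,m,s,1/\gamma)$ makes $V$ accept $x$,
in a single session, with probability at least $\gamma/4$.
\end{proposition}

\textbf{Proof} (of Theorem \ref{main}). Let $S$ be the simulator for the cutoff
verifier, and let the polynomial $t(n)$ bound its expected running time. Put
$\alpha=1/p(n)$. Stop $S$ after $4t/\alpha$ steps, defer its measurements, and
pad the number of queries to a power of two using $W_0$. The decision procedure
prepares the initial state of Figure~\ref{ver}, runs this circuit and applies
the test. It is QPT.

Let $x\in\cL_{yes}$. By Lemma~\ref{real} and Definition~\ref{zk}, the output of
the untruncated simulator passes with probability at least $\alpha$ minus a
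negligible amount. By Markov's inequality, truncation loses at most $\alpha/4$.
So for large $n$ the test passes with probability at least $\alpha/2$.

Let $x\in\cL_{no}$ and $\gamma=\alpha/4$. The right-hand side of (\ref{mbound})
is $O(k^5\log^2n)$, so (\ref{mbound}) holds for large $n$. If the test passed
with probability at least $\gamma$ on infinitely many such $x$,
Proposition~\ref{red} would contradict soundness. So for large $n$ it passes
with probability less than $\alpha/4$.

Polynomially many repetitions distinguish the two cases. \hfill$\square$

\subsection{Implementation and analysis of the cheating prover}

\textbf{Proof} (of Proposition \ref{red}). Fix the parameters
\[ \eta=\frac1{40N^2},\qquad\zeta=N\eta,\qquad
\delta=\frac{\eta\sqrt\gamma}q,\qquad\lambda=2+\ln\frac1\delta . \]
Then (\ref{mbound}) says that $m\ge N\lambda^2/\eta^2$. Write the run of $S$ as
$\psi_t=A_tO\psi_{t-1}$ for $t\in[q]$. The unitaries $A_t$ do not touch the
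private registers, and $\psi_0$ is a unit vector with $D=0$. Put $\psi=\psi_q$.
By assumption $\|T_{[m]}\psi\|^2\ge\gamma$.

We proceed in five steps: conditioning on some of the tests, isolating the last
entry into a round, finding a session whose stop coins are fresh, exchanging
cutoffs in that session, and assembling the prover.

\begin{itemize}\item\textsf{Conditioning on some of the tests}\end{itemize}

Start with $Z=\emptyset$. While some $j\notin Z$ has
$\|\Bad_jT_Z\psi\|>\eta\|T_Z\psi\|$, add it to $Z$. Each addition multiplies
$\|T_Z\psi\|^2$ by less than $1-\eta^2$, and this quantity is always at least
$\gamma$. Since $\delta\le\sqrt\gamma$, the final set satisfies
\begin{equation}\label{Zsize}
|Z|\le\frac{\ln(1/\gamma)}{\eta^2}\le\frac{2\ln(1/\delta)}{\eta^2}
<\frac{\lambda^2}{\eta^2}.
\end{equation}
Add a clock register $E$ with basis $\ket1,\dots,\ket q$, and let $\ket e$ be
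its uniform superposition. The rest of the proof studies the unit vector
\[ v=\ket e\otimes T_Z\psi/\|T_Z\psi\| . \]
By the choice of $Z$,
\begin{equation}\label{notbad}
\|\Bad_jv\|\le\eta\qquad\text{for all }j\notin Z.
\end{equation}

\begin{itemize}\item\textsf{The last entry into a round}\end{itemize}

For $i\in[k]$ let $O_{>i}$ be the oracle $O$ with $W_1,\dots,W_i$ replaced by
the identity. Define
\[ R_{i,t}=(A_qO_{>i})\cdots(A_{t+1}O_{>i})A_t,\qquad
\Omega_i=\proj e\;T_Z\sum_{t=1}^q\proj t_E\otimes R_{i,t}. \]
Thus $R_{i,t}$ finishes the simulation from time $t$ with the first $i$ rounds
frozen. The operator $\Omega_i$ is a contraction with an efficient
implementation.

\begin{lemma}\label{last}
For each $i\in[k]$ there is a vector $u_i$ with
\[ v=\Omega_iG_iu_i,\qquad\Pi_iu_i=u_i,\qquad\|u_i\|\le2q/\sqrt\gamma . \]
\end{lemma}

\textbf{Proof} (of Lemma \ref{last}). The operator $W_h-I$ is supported on the
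levels $h-1$ and $h$. Hence $P_{\ge i}W_h=P_{\ge i}$ for $h<i$, and $W_h$
commutes with $P_{\ge i}$ for $h>i$. For $h=i$ we have
$P_{\ge i}W_i=P_{\ge i}+F_i(I-F_i^\dagger)$. Together these give
\[ P_{\ge i}O=O_{>i}P_{\ge i}+G_i\,\proj i_Q\,J_i(I-F_i^\dagger). \]
Let $u_{i,t}=\proj i_Q\,J_i(I-F_i^\dagger)\psi_{t-1}$. This vector has norm at
most $2$ and is fixed by $\Pi_i$. Since $A_t$ commutes with $P_{\ge i}$,
\[ P_{\ge i}\psi_t=A_tO_{>i}P_{\ge i}\psi_{t-1}+A_tG_iu_{i,t}. \]
As $P_{\ge i}\psi_0=0$, induction yields
$P_{\ge i}\psi=\sum_tR_{i,t}G_iu_{i,t}$. Finally $T_Z=T_ZP_{\ge i}$, so the
vector
\[ u_i=\frac{\sqrt q}{\|T_Z\psi\|}\sum_t\ket t\otimes u_{i,t} \]
has the three properties. \hfill$\square$

\begin{itemize}\item\textsf{A session whose stop coins are fresh}\end{itemize}

The vector $u_i$ has fresh stop coins, but the map from $u_i$ to $v$ is a
post-selection, and the prover cannot afford to post-select in every round. We
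replace it by a map that is nearly reversible on $v$. The next lemma shows that
this disturbs the freshness of few coins. It depends on $1/\delta$ only
logarithmically, which matters because $q$ may be much larger than $m$.

\begin{lemma}\label{chain}
Let $X$ be a contraction, let $\Lambda_0\preceq\dots\preceq\Lambda_m$ be
projectors, and let $\Phi_j=f_\delta(X\Lambda_j)$. Let $v=Xu$ be a unit vector,
where $\Lambda_0u=u$. Then
\begin{enumerate}
\item[(a)] $\|\Phi_j\Phi_j^\dagger v-v\|\le\delta\|u\|/2$ for every $j$;
\item[(b)] $\sum_{j=1}^m\|(\Lambda_j-\Lambda_{j-1})\Phi_j^\dagger v\|^2
\le(2+\ln(1/\delta))^2$.
\end{enumerate}
\end{lemma}

\textbf{Proof} (of Lemma \ref{chain}). Let $\Gamma_j=X\Lambda_jX^\dagger$, so
that $0\preceq\Gamma_0\preceq\dots\preceq\Gamma_m\preceq I$.

(a) We have $\Phi_j\Phi_j^\dagger=\Gamma_j(\Gamma_j+\delta^2I)^{-1}$ and
$v=X\Lambda_ju$. Therefore
\[ v-\Phi_j\Phi_j^\dagger v=\delta^2(\Gamma_j+\delta^2I)^{-1}X\Lambda_ju . \]
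The singular values of the operator applied to $u$ have the form
$\delta^2\sigma/(\sigma^2+\delta^2)$, which is at most $\delta/2$.

(b) Let $\Delta_j=\Lambda_j-\Lambda_{j-1}$, which is a projector. For $r\ge0$
let $c=\delta^2+r^2$ and $\Theta_j=\Theta_j(r)=\Gamma_j+cI$. The identity
$a^{-1/2}=\frac2\pi\int_0^\infty(a+r^2)^{-1}dr$ gives
\begin{equation}\label{integral}
\Delta_j\Phi_j^\dagger v=\Delta_jX^\dagger(\Gamma_j+\delta^2I)^{-1/2}v
=\frac2\pi\int_0^\infty\Delta_jX^\dagger\Theta_j(r)^{-1}v\,dr .
\end{equation}
For positive definite $A$ and $B$,
\[ B^{-1}-A^{-1}-A^{-1}(A-B)A^{-1}=(B^{-1}-A^{-1})\,B\,(B^{-1}-A^{-1})\succeq0 . \]
Take $A=\Theta_j$ and $B=\Theta_{j-1}$, so that $A-B=X\Delta_jX^\dagger$. We get
\[ \|\Delta_jX^\dagger\Theta_j^{-1}v\|^2
=v^\dagger\Theta_j^{-1}(\Theta_j-\Theta_{j-1})\Theta_j^{-1}v
\le v^\dagger(\Theta_{j-1}^{-1}-\Theta_j^{-1})v . \]
The sum over $j$ telescopes, and is at most
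$\frac1c-\frac1{1+c}=\frac1{c(1+c)}$. The square root of this bound is at most
$\min(1/\delta,\,1/r,\,1/r^2)$. Apply the triangle inequality to
(\ref{integral}), in the direct sum over $j$:
\[ \Big(\sum_j\|\Delta_j\Phi_j^\dagger v\|^2\Big)^{1/2}
\le\int_0^\delta\frac{dr}\delta+\int_\delta^1\frac{dr}r+\int_1^\infty\frac{dr}{r^2}
=2+\ln\frac1\delta . \]
This proves the lemma. \hfill$\square$

\medskip
For each $i\in[k]$, apply Lemma~\ref{chain} with $X=\Omega_iG_i$, $u=u_i$ and
the projectors
\[ \Lambda_{i,j}=\bigotimes_{j'>j}\Pi_{i,j'}\qquad(j=0,\dots,m). \]
The hypotheses hold by Lemma~\ref{last}, and $\delta\|u_i\|/2\le\eta$. Write
$\Phi_{i,j}=f_\delta(\Omega_iG_i\Lambda_{i,j})$. The vector
$\Phi_{i,j}^\dagger v$ is fixed by $\Lambda_{i,j}$, and
$\Lambda_{i,j}-\Lambda_{i,j-1}=(I-\Pi_{i,j})\Lambda_{i,j}$. So by part (b), for
each $i$ at most $\lambda^2/\eta^2$ sessions $j$ have
$\|(I-\Pi_{i,j})\Phi_{i,j}^\dagger v\|>\eta$.

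By (\ref{Zsize}) and $m\ge(k+1)\lambda^2/\eta^2$, some session $j\notin Z$ is
exceptional for no $i$. \emph{Fix this session.} From now on we write
$H,C_i,Y,\Phi_i$ for $H_j,C_{i,j},Y_j,\Phi_{i,j}$. Put
$y_i=\Pi_{i,j}\Phi_i^\dagger v$. By the choice of $j$ and part (a),
\begin{equation}\label{backforth}
\|\Phi_i^\dagger v-y_i\|\le\eta,\qquad\|\Phi_iy_i-v\|\le2\eta
\qquad(i\in[k]).
\end{equation}

\begin{itemize}\item\textsf{Exchanging cutoffs}\end{itemize}

\textbf{Blocks.} Consider $X_i=\Omega_iG_i\Lambda_{i,j}$. The operators $G_h$
use $H,C_1,\dots,C_i$ only as controls. The other constituents of $X_i$ do not
touch these registers: $O_{>i}$ checks freshness only for rounds after $i$, and
$T_Z$ and $\Lambda_{i,j}$ concern other sessions. So $X_i$, and hence $\Phi_i$,
is block-diagonal in the standard basis of $H,C_1,\dots,C_i$. Let
$\Phi_i(\ell,c)$ be the block of $\Phi_i$ at $H=\ell$ and
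$C_1\cdots C_i=0^{i-1}c$.

Let $\bar X_i$ be $X_i$ with session $j$ switched off, that is, with every
$G_{h,j}$ replaced by the identity. Put $\bar\Phi_i=f_\delta(\bar X_i)$.
\emph{These operators do not act on $Y$.} If $H=i$ or $C_i=1$, session $j$ is
answered in no round $h\ge i$. If $H=i+1$ and $C_1\cdots C_i=0^i$, it is
answered in round $i$ and in no later round. In the latter case the block of
$X_i$ is $\bar X_i\widetilde V_i$, because $\widetilde V_i$ on session $j$
commutes with $\Lambda_{i,j}$ and with the other factors of $G_i$. Therefore
\begin{equation}\label{blocks}
\Phi_i(i,0)=\Phi_i(i,1)=\Phi_i(i+1,1)=\bar\Phi_i,\qquad
\Phi_i(i+1,0)=\bar\Phi_i\widetilde V_i .
\end{equation}

\textbf{Components.} For $\ell\in[N]$ and a string $\sigma$ of length
$h\le k$, let $\mu(\ell,\sigma)$ be the amplitude of $\ket\ell\ket\sigma$ in
the initial state of $H,C_1,\dots,C_h$. For a vector $w$ define
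\[ w[\ell,\sigma]=\mu(\ell,\sigma)^{-1}\big(\bra\ell\bra\sigma\big)w , \]
a vector on the remaining registers. We use only strings of the form
$0\cdots0$ or $0\cdots01$. For these $\mu\ge1/N$, with equality for $0^{i-1}1$
and for $0^k$. So $\|w[\ell,\sigma]\|\le N\|w\|$. Put
\[ a(\ell,i)=v[\ell,0^{i-1}]\quad(i\in[N]),\qquad
b(\ell,i)=v[\ell,0^{i-1}1]\quad(i\in[k]). \]
The vector $a(i,i)$ is the ``final state for cutoff $i$'' of the overview.

The bound (\ref{notbad}) applies to each summand of $\Bad_j$. It gives
\begin{equation}\label{indep}
\|b(i,i)-b(i+1,i)\|\le\sqrt2\,\zeta\quad(i\in[k]),\qquad
\|(I-\Acc)\,a(N,N)\|\le\zeta .
\end{equation}

In $y_i$ the coin $C_i$ is exactly fresh. Hence there are vectors $z(\ell,i)$
with
\[ y_i[\ell,0^{i-1}]=\ket{\chi_i}\otimes z(\ell,i),\qquad
y_i[\ell,0^{i-1}0]=y_i[\ell,0^{i-1}1]=z(\ell,i). \]
Let $\Phi_i(\ell)=\sum_c\proj c_{C_i}\otimes\Phi_i(\ell,c)$. Taking components
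in (\ref{backforth}), we obtain the following for all $\ell\in[N]$ and
$i\in[k]$, with $z=z(\ell,i)$:
\begin{align}
\|\Phi_i(\ell)^\dagger a(\ell,i)-\ket{\chi_i}\otimes z\|&\le\zeta,&
\|\Phi_i(\ell)(\ket{\chi_i}\otimes z)-a(\ell,i)\|&\le2\zeta,\label{c1}\\
\|\Phi_i(\ell,1)^\dagger b(\ell,i)-z\|&\le\zeta,&
\|\Phi_i(\ell,1)z-b(\ell,i)\|&\le2\zeta,\label{c2}\\
\|\Phi_i(\ell,0)^\dagger a(\ell,i+1)-z\|&\le\zeta,&
\|\Phi_i(\ell,0)z-a(\ell,i+1)\|&\le2\zeta.\label{c3}
\end{align}

\begin{lemma}\label{step}
For every $i\in[k]$,
\[ \big\|\,\bar\Phi_i\widetilde V_i\bar\Phi_i^\dagger\,\bra{\chi_i}_{C_i}\,a(i,i)
-a(i+1,i+1)\,\big\|\le9\zeta . \]
\end{lemma}

\textbf{Proof} (of Lemma \ref{step}). We use (\ref{blocks}) throughout. By
(\ref{c1}) and (\ref{c2}) with $\ell=i$, both $\bra{\chi_i}a(i,i)$ and $b(i,i)$
are within $2\zeta$ of $\bar\Phi_iz(i,i)$. With (\ref{indep}) this gives
\[ \|\bra{\chi_i}a(i,i)-b(i+1,i)\|\le(4+\sqrt2)\zeta . \]
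By (\ref{c2}) with $\ell=i+1$, the vector $\bar\Phi_i^\dagger b(i+1,i)$ is
within $\zeta$ of $z(i+1,i)$. By (\ref{c3}) with $\ell=i+1$, the vector
$\bar\Phi_i\widetilde V_iz(i+1,i)$ is within $2\zeta$ of $a(i+1,i+1)$. All the
operators are contractions, so the total error is at most $(7+\sqrt2)\zeta$.
\hfill$\square$

\begin{lemma}\label{norm}
$\|\Acc\,a(N,N)\|\ge1-(8k+1)\zeta$.
\end{lemma}

\textbf{Proof} (of Lemma \ref{norm}). By (\ref{c1})--(\ref{c3}), the norms of
$a(\ell,i)$, $b(\ell,i)$ and $a(\ell,i+1)$ all lie between
$\|z(\ell,i)\|-\zeta$ and $\|z(\ell,i)\|+2\zeta$. So any two of them differ by
at most $3\zeta$. Passing through $b(i,i)$ and $b(i+1,i)$, and using
(\ref{indep}), we see that the norms of $a(i,i)$ and $a(i+1,i+1)$ differ by at
most $8\zeta$.

Since $\frac1N\sum_\ell\|a(\ell,1)\|^2=\|v\|^2=1$, some $\ell$ has
$\|a(\ell,1)\|\ge1$. The sequence
\[ a(\ell,1),\ a(\ell,2),\ \dots,\ a(\ell,\ell),\ a(\ell+1,\ell+1),\ \dots,\ a(N,N) \]
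has $k$ steps, and each loses at most $8\zeta$ in norm. Hence
$\|a(N,N)\|\ge1-8k\zeta$. The second bound in (\ref{indep}) completes the
proof. \hfill$\square$

\begin{itemize}\item\textsf{The prover and its success probability}\end{itemize}

The operator $\bar X_i$ has an efficient implementation that does not touch
$Y$. By Proposition~\ref{impl}, so does a contraction $\widehat\Phi_i$ with
$\|\widehat\Phi_i-\bar\Phi_i\|\le\eta$. The prover $P^*$ is described in
Figure~\ref{prover}. The set $Z$ and the index $j$ are hard-wired, and its size
is $\mathrm{poly}(n,m,s,1/\gamma)$.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.93\textwidth}\small
The external verifier $V$ holds $Y=Y_j$. The register $H_j$ is not used. The
prover holds all other registers of $S$ and $V^*$, and the clock $E$. If any
measurement or implementation below does not succeed, it gives up.
\begin{description}
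\item[Preparation.] Receive $K_j$ from $V$. Initialize the other registers as
in Figure~\ref{ver}, and set $E$ to $\ket e$. Run $S$ with session $j$ switched
off. Measure $T_Z$, where acceptance counts as success.
\item[Round $i$, for $i=1,\dots,k$.]\mbox{}
\begin{enumerate}
\item Measure $\Pi_{i,j}$, where acceptance counts as success. Discard
$C_{i,j}$.
\item Apply $\widehat\Phi_i^\dagger$.
\item Send $M_j$ to $V$, receive it back, and flip $B_j$.
\item Apply $\widehat\Phi_i$.
\end{enumerate}
\end{description}
\end{minipage}}
\caption{\label{prover}\small The cheating prover $P^*$}
\end{figure}

We follow the unnormalized joint state of $P^*$ and $V$ on the branch where
$P^*$ does not give up. The oracle $O$ and the projector $T_Z$ are
block-diagonal in $H$, and in the block $H=1$ session $j$ is switched off. So
the state after the preparation is exactly $\|T_Z\psi\|\cdot a(1,1)$. In round
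$i$ the two parties together apply the contraction
\[ \Psi_i=\widehat\Phi_i\widetilde V_i\widehat\Phi_i^\dagger\,\bra{\chi_i}_{C_i}. \]
Since $\|a(i,i)\|\le N$, using $\widehat\Phi_i$ in place of $\bar\Phi_i$ adds
at most $2\eta N=2\zeta$ to the error in Lemma~\ref{step}. Thus
$\|\Psi_ia(i,i)-a(i+1,i+1)\|\le11\zeta$, and by induction
\[ \|\Psi_k\cdots\Psi_1\,a(1,1)-a(N,N)\|\le11k\zeta . \]
With Lemma~\ref{norm},
\[ \|\Acc\,\Psi_k\cdots\Psi_1\,a(1,1)\|\ \ge\ 1-(19k+1)\zeta\ \ge\ 1-19N^2\eta
\ =\ \frac{21}{40}. \]
So $V$ accepts with probability at least
$(21/40)^2\|T_Z\psi\|^2>\gamma/4$. For a classical protocol $P^*$ measures
$M_j$ before sending it. As noted after Definition~\ref{arg}, this does not
change the probability. The proof of Proposition~\ref{red} is complete.
\hfill$\square$

\subsection{Comments and clarifications}

\begin{corollary}
Unless $\NP\subseteq\BQP$, there is no argument for an $\NP$-complete language
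that is black-box concurrent ZK, or black-box concurrent $\epsilon$-ZK, against
quantum verifiers. This holds in the plain model and in the BPK model, for any
polynomial number of rounds. The same holds with $\QMA$ in place of $\NP$.
\end{corollary}

\textbf{Proof.} Apply Theorem~\ref{main} with $m=nk^5$ and $\epsilon=1/2$.
\hfill$\square$

\begin{corollary}
Let $\cL\notin\BQP$ have a $k$-round argument that is $(m,1/2)$-black-box
parallel ZK. Then there is a constant $c>0$ such that
$k\ge c\,(m/\log^2n)^{1/5}$ for infinitely many $n$.
\end{corollary}

\textbf{Proof.} Otherwise $m/(k^5\log^2n)\to\infty$, and Theorem~\ref{main}
applies. \hfill$\square$

\medskip
\textbf{On bounded concurrency.} The protocol of \cite{ACL21} uses
$m^7\cdot\mathrm{poly}(n)$ rounds for $m$ sessions, assuming post-quantum
one-way functions. So for $m\ge n^{\Omega(1)}$, under that assumption and
$\NP\not\subseteq\BQP$, the black-box round complexity of $m$-bounded concurrent
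ZK for $\NP$ is $m^{\Theta(1)}$. We do not determine the exponent.

\textbf{On the BPK model.} Our verifier registers one key per session, as the
model allows. The theorem does not cover a variant in which the number of keys
is bounded before the protocol is designed.

\textbf{On non-black-box simulation.} The proof uses the fact that the
simulator reaches the verifier's private registers only through $O$. It does
not apply to simulators that evaluate the verifier's circuit in other ways,
such as those of \cite{BS20,ABGKM21}. Whether such a simulator can achieve
unbounded concurrency remains open. Theorem~\ref{main} shows that, outside
$\BQP$, any solution in the plain or BPK model has to be non-black-box.

\end{document}
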